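\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\begin{center}
{\Large \bf Local Euclidean factors of manifolds

\vspace*{1mm}

with degenerate Ricci curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{3mm}

{\footnotesize
\textbf{Abstract.} Let $M$ be a complete Riemannian $n$-manifold of
finite volume whose sectional curvature does not take both signs at
any point, and let $r$ be the maximal rank of its Ricci tensor. We
prove that an open dense subset of $M$ is locally a Riemannian
product of $\RR^{n-r}$ and an $r$-dimensional manifold. For
nonpositive curvature, such a splitting was known on the set where
the rank equals $r$, which need not be dense. For nonnegative
curvature, it had been studied for $r\le 2$ and for $n=4$. It follows
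that a real-analytic metric of nonnegative sectional curvature on a
closed manifold with finite fundamental group has positive Ricci
curvature on an open dense set. For $n\ge 4$ the sign condition
cannot be omitted.
}

\vspace*{5mm}

\textbf{1. The Guler--Zheng splitting theorem.}
A Riemannian product with a Euclidean factor has a degenerate Ricci
tensor. The following converse is due to Guler and Zheng \cite{GZ}:

\noindent
\textit{Let $M^n$ be a compact manifold of nonpositive sectional
curvature, and let $U$ be the open set where the Ricci tensor has its
maximal rank $r$. Then the universal cover of each component of $U$
is isometric to a product $\RR^{n-r}\times N^r$.}

This theorem is used, for instance, in the study of nonpositively
curved four-manifolds with zero Euler characteristic \cite{CRW}.
It concerns the {\em nullity space} of Chern and Kuiper \cite{CK},
$$
\Gamma_x=\{T\in T_xM: R(X,Y)T=0 \text{ for all } X,Y\},
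\qquad \mu(x)=\dim\Gamma_x .
$$
Indeed, if the sectional curvature at $x$ does not take both signs,
then $\Gamma_x$ is the kernel of the Ricci tensor.

Florit and Ziller \cite{FZ} obtained the same splitting for complete
manifolds of finite volume with $\mu\ge n-2$. Brooks \cite{Br}
studied nonnegative curvature when $\mu\ge n-2$ and when $n=4$.
Positive nullity alone does not give a splitting, even on a compact
manifold: Gorodski and Guimar\~aes \cite{GG} found a compact
irreducible locally homogeneous five-manifold with $\mu=1$.

To our knowledge, two questions have remained open. The first is
whether the theorem of Guler and Zheng holds for nonnegative
curvature in all dimensions. The second, for either sign, is whether
the Euclidean factor persists outside $U$. If $r\le2$, the
complement of $U$ consists of flat points and the second question
does not arise. If $r\ge 3$, the complement may contain open sets of
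any smaller nonzero rank other than one. The leaves of $\Gamma$ in
these sets need not be complete, so recurrence along the leaves is
not directly available.

\textbf{2. A splitting theorem on a dense set.}
We answer both questions affirmatively. Manifolds are connected,
metrics are of class $C^\infty$, and no bound on the curvature is
assumed.

\begin{theorem}
Let $M^n$ be a complete Riemannian manifold of finite volume such
that at each point the sectional curvatures are all nonnegative or
all nonpositive. Let $r$ be the maximal rank of the Ricci tensor.
Then:
\begin{itemize}
\item[(i)] Every point of an open dense subset of $M$ has a
neighborhood isometric to an open subset of a product
$\RR^{n-r}\times N^r$.
\item[(ii)] The universal cover of each component of the set where
the rank equals $r$ is isometric to a product $\RR^{n-r}\times N^r$.
\item[(iii)] If the metric is real-analytic, then the Euclidean de
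Rham factor of the universal cover of $M$ has dimension $n-r$.
\end{itemize}
\end{theorem}

In particular, if some nonempty open subset of such a manifold,
however small, has no local Euclidean factor, then the Ricci tensor
is definite somewhere on $M$. For nonnegative curvature we also
obtain the following.

\textbf{Corollary.} \textit{Let $M^n$ be a closed manifold with a
real-analytic metric of nonnegative sectional curvature. Then on an
open dense set the Ricci tensor has rank $n-k$, where $k$ is the rank
of a free abelian subgroup of finite index in $\pi_1(M)$. If
$\pi_1(M)$ is finite, then $\Ric>0$ on an open dense set.}

The sign of the curvature enters only through an algebraic property.
Call a vector $Z\in T_xM$ {\em Jacobi-null} if $R(Y,Z)Z=0$ for all
$Y\in T_xM$, and consider the condition
$$
\text{every Jacobi-null vector of $M$ belongs to $\Gamma$.}
\leqno{(\mathrm{C})}
$$
Let $E_x\subset\Gamma_x$ be the space of vectors $v$ such that
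$$
(\nabla^jR)(X_1,\ldots,X_j;Y,Y')\,v=0
$$
for all $j\ge0$ and all $X_1,\ldots,X_j,Y,Y'\in T_xM$, and put
$e(x)=\dim E_x$. Thus $E_x$ is the common kernel of the infinitesimal
holonomy algebra at $x$ (see \cite{KN}, Chapters II and III).

\begin{theorem}
Let $M$ be a complete Riemannian manifold of finite volume
satisfying {\rm (C)}, and let $\nu=\min\mu$. Then $e(x)\ge\nu$ at
every point $x\in M$. Moreover, assertions {\rm (i)--(iii)} of
Theorem $1$ hold with $r=n-\nu$, the set in {\rm (ii)} being
$\{\mu=\nu\}$.
\end{theorem}

By Lemma 6 below, Theorem 2 contains Theorem 1 and the splitting
theorem of \cite{FZ}. It also applies to complete K\"ahler manifolds
of finite volume with semidefinite holomorphic sectional curvature.
For compact K\"ahler manifolds, global splitting theorems are
available by complex-geometric methods; see \cite{L} and \cite{HLWZ}.

The dense set in (i) cannot be replaced by $M$, and the corollary is
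false for smooth metrics. To see this, take a disc whose curvature is
positive in the interior and vanishes to infinite order along its
geodesic boundary, with a rotationally symmetric metric. Multiply it
by a circle whose length is that of the boundary, and glue two copies
so as to interchange the two circles. The result is a nonnegatively
curved $S^3$ with $r=2$, which is not a local product along the
gluing torus (see \cite{FZ2}). Finite volume is also needed: there
are many complete locally irreducible manifolds with $\mu=n-2$
(see \cite{BKV}).

Finally, condition (C) cannot be omitted if $n\ge4$. The following
example is related to the homogeneous ones of \cite{DOV} and
\cite{GG}. Put
$$
c(t)=(1,\cos t,\sin t)^{\top},\qquad
G(t)=I+\varepsilon\int_0^t\cos 3s\;c(s)c(s)^{\top}ds .
$$
The entries of $cc^\top$ are trigonometric polynomials of degree at
most two, so $G$ is $2\pi$-periodic. For small $\varepsilon>0$, the
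metric $dt^2+G(t)$ on $S^1\times T^3$ is real-analytic and positive
definite. The tori $t=\mathrm{const}$ are flat, and their second
fundamental forms $\frac12G'$ are parallel and of rank at most one.
By the Gauss and Codazzi equations, the curvature tensor is determined
by its components
$$
\langle R(X,\partial_t)\partial_t,Y\rangle
=X^\top\left(-\tfrac12G''+\tfrac14G'G^{-1}G'\right)Y ,
$$
where $X$ and $Y$ are tangent to $T^3$; the components with at most
one argument $\partial_t$ vanish. The matrix in parentheses has the form
$$
-\tfrac{\varepsilon}{2}\cos3t\,(c'c^\top+c\,c'^{\top})+\lambda(t)\,cc^\top .
$$
Hence $\Gamma$ always contains the vector
$T=c\times c'=(1,-\cos t,-\sin t)^\top$, and is spanned by it where
$\cos 3t\ne0$. Since $G'T=0$, we have $\nabla_{\partial_t}T=T'$, which
is not proportional to $T$. So $\mu\ge1$ everywhere, but no open set
carries a nonzero parallel vector field. Products with flat tori give
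examples in higher dimensions. In particular, the finite-volume
splitting stated for $n=4$ in \cite{Br} needs an additional hypothesis
when the nullity is not constant.

The proof of Theorem 2 has two parts. First, $e$ is preserved up to
and including the endpoint of a geodesic tangent to $\Gamma$
(Lemma 3). This extends the argument for completeness of the leaves of
minimal nullity \cite{M}, and it allows us to find complete leaves
inside the set $\{e<\nu\}$. Second, along complete leaves in a set of
finite volume, the derivatives of sections of $\Gamma$ are Jacobi-null
(Lemma 5). Recurrence was used for such purposes in \cite{FZ} and
\cite{Br}. For homogeneous spaces, Jacobi-null vectors outside the
nullity were found by Di Scala, Olmos and Vittone \cite{DOV}.

\textbf{3. Basic equations along the nullity.}
Throughout, $M$ is complete and
$R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. By the symmetries of $R$,
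a vector $T$ lies in $\Gamma$ if and only if $R(T,X)=0$ for all $X$.
The functions $\mu$ and $e$ are upper semicontinuous, since at each
point the corresponding subspace is cut out by finitely many linear
equations with continuous coefficients.

Let $V\subset M$ be an open set on which $\mu$ is constant. Then
$\Gamma$ is a smooth subbundle over $V$. Denote by $P$ the orthogonal
projection onto $\Gamma$. For $T\in\Gamma$, define an endomorphism
$A_T$ of the tangent space by
$$
A_TX=(\nabla_XP)T .
$$
If $T$ is a section of $\Gamma$, then $A_TX$ is the component of
$\nabla_XT$ in $\Gamma^\perp$. Up to sign, $A$ is the splitting tensor
of \cite{R}.

Let $T$ and $T'$ be sections of $\Gamma$. Differentiating
$R(Y,T)T'=0$, we find $(\nabla_XR)(Y,T)T'=0$. The second Bianchi
identity then gives $(\nabla_TR)(X,Y)T'=0$, that is,
$R(X,Y)\nabla_TT'=0$. Therefore
\begin{equation}\label{eq:1}
\nabla_TP=0\quad\text{for } T\in\Gamma,
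\qquad\text{and so}\qquad A_T\Gamma=0 .
\end{equation}
In particular, the leaves of $\Gamma$ are totally geodesic. A geodesic
that starts tangent to $\Gamma$ remains tangent to $\Gamma$ as long as
it stays in $V$.

Fix $x\in V$ and $T\in\Gamma_x$. Extend $T$ to a local section of
$\Gamma$ with $\nabla_XT=A_TX$ at $x$; for this, apply $P$ to an
extension whose covariant derivative vanishes at $x$. For $y$ near $x$
and $t\in\RR$, put
$$
\varphi_t(y)=\exp_y(tT(y)),\qquad \gamma(t)=\varphi_t(x),\qquad
J_t=I+tA_{T(x)} .
$$
Let $\Pi_t:T_yM\to T_{\varphi_t(y)}M$ be parallel transport along
$s\mapsto\varphi_s(y)$. We use the same symbol for its action on
tensors.

\begin{lemma}
Suppose that $\gamma([0,t])\subset V$. Then $d\varphi_t=\Pi_tJ_t$ at
$x$, and in a neighborhood of $x$ the map $\Pi_t$ carries the
connection $\nabla$ to the pullback connection $\varphi_t^*\nabla$.
Consequently, for $X,Y\in T_xM$,
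\begin{equation}\label{eq:2}
R_{\gamma(t)}(\Pi_tJ_tX,\Pi_tJ_tY)\,\Pi_t=\Pi_t\,R_x(X,Y).
\end{equation}
\end{lemma}

{\sf Proof.} For $y$ close to $x$, the geodesic $\varphi_s(y)$,
$0\le s\le t$, stays in $V$ and is tangent to $\Gamma$. Hence
$R(\partial_s\varphi,\cdot)=0$ along it. The Jacobi field
$d\varphi_s(X)$ along $\gamma$ therefore has zero second derivative.
Its initial value is $X$ and its initial derivative is $A_TX$, which
gives the first claim.

Let $\sigma$ be a vector field near $x$, and let $D$ denote covariant
differentiation along the map $(s,y)\mapsto\varphi_s(y)$. Then
$$
D_sD_X(\Pi_s\sigma)=D_XD_s(\Pi_s\sigma)
+R(\partial_s\varphi,d\varphi_sX)\,\Pi_s\sigma=0 .
$$
Thus $D_X(\Pi_t\sigma)=\Pi_t\nabla_X\sigma$, which is the second
claim. Equation \eqref{eq:2} compares the curvatures of the two
connections. \qed

\textbf{4. The space $\boldsymbol{E}$ at the end of a nullity geodesic.}
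We first recall how $E$ detects Euclidean factors.

\begin{lemma}
If $e$ is constant on an open set $W$, then $W$ is locally a
Riemannian product with a Euclidean factor of dimension $e$.
\end{lemma}

{\sf Proof.} At a given point of $W$, the space $E$ is the common
kernel of finitely many of the tensors $\nabla^jR$. At nearby points
their common kernel contains $E$ and has dimension at most $e$, so it
equals $E$. Hence $E$ is a smooth subbundle. If $v$ is a section of
$E$, differentiating $(\nabla^jR)(\cdots)v=0$ gives
$(\nabla^jR)(\cdots)\nabla_Xv=0$ for every $j$. So $E$ is parallel.
It is flat because $E\subset\Gamma$, and the local de Rham theorem
applies. \qed

In the next lemma, the point $\gamma(b)$ is not assumed to lie in $V$.

\begin{lemma}
Suppose that $0<b<\infty$ and $\gamma([0,b))\subset V$. Then
$$
\Gamma_{\gamma(b)}=\Pi_b\Gamma_x,\qquad E_{\gamma(b)}=\Pi_bE_x .
$$
\end{lemma}

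{\sf Proof.} By continuity, both \eqref{eq:2} and the formula
$d\varphi_t=\Pi_tJ_t$ hold for $t=b$. If $J_bX=0$, then \eqref{eq:2}
gives $R_x(X,\cdot)=0$. So $X\in\Gamma_x$, and by \eqref{eq:1} we get
$X=J_bX=0$. Thus $J_b$ is invertible, and $\varphi_b$ is a local
diffeomorphism at $x$. The first equality now follows from
\eqref{eq:2}.

On a fixed neighborhood of $x$, consider the connections
$$
\nabla^t=\Pi_t^{-1}\circ(\varphi_t^*\nabla)\circ\Pi_t,\qquad 0\le t\le b,
$$
in the bundle $TM$. Their coefficients are smooth jointly in $t$ and
in the point. By Lemma 1, for each $t<b$ we have $\nabla^t=\nabla$ in
some neighborhood of $x$. These neighborhoods may shrink as $t\to b$,
but all derivatives of the coefficients at $x$ are continuous in $t$.
Hence $\nabla^b$ and $\nabla$ have the same infinite jet at $x$.

By the Leibniz rule and induction on $j$, the space $E_x$ is the
common kernel at $x$ of the endomorphisms
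$$
\nabla_{X_1}\cdots\nabla_{X_j}\big(R(Y,Y')\big),\qquad j\ge0,
$$
where $X_1,\ldots,X_j,Y,Y'$ are arbitrary vector fields. This
description makes sense for a connection in any vector bundle. It
depends only on the infinite jet of the connection, and it is
invariant under bundle isomorphisms covering local diffeomorphisms.
Applied to $\nabla^b$, it yields $\Pi_b^{-1}E_{\gamma(b)}$. This
proves the second equality. \qed

\textbf{5. Complete leaves in a set of finite volume.}
In this section $V$ is an open set of finite volume on which $\mu$ is
constant. We assume that $V$ is {\em saturated}: every geodesic of $M$
tangent to $\Gamma$ at a point of $V$ stays in $V$ for all time. We say
that a tensor field $\Phi$ on $V$ is {\em parallel along} $\Gamma$ if
$\nabla_T\Phi=0$ for all $T\in\Gamma$.

\begin{lemma}
For all $T\in\Gamma$ and all tangent vectors $X,Y$,
\begin{equation}\label{eq:3}
R(A_TX,Y)+R(X,A_TY)=0 .
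\end{equation}
If a tensor field $\Phi$ is parallel along $\Gamma$, then so is
$\nabla\Phi$, and
\begin{equation}\label{eq:4}
\nabla_{A_TX}\Phi=0 .
\end{equation}
\end{lemma}

{\sf Proof.} We may assume $\mu>0$. Let $\mathcal B$ be the bundle of
open unit balls in $\Gamma|_V$. The connection $P\nabla$ identifies a
tangent space of $\mathcal B$ with $T_xM\oplus\Gamma_x$. The resulting
Riemannian measure $m$ on $\mathcal B$ is finite. Since $V$ is
saturated, the geodesic flow restricts to a flow $\Psi_t$ on
$\mathcal B$.

A tangent vector $(X,S)$ at $T\in\mathcal B$ corresponds to the Jacobi
field with initial value $X$ and initial derivative $A_TX+S$. This
field has zero second derivative, and $\Pi_t$ commutes with $P$ by
\eqref{eq:1}. Therefore
$$
d\Psi_t(X,S)=\big(\Pi_t(X+tA_TX+tS),\ \Pi_tS\big).
$$
So the Jacobian of $\Psi_t$ at $T$ is the polynomial $\det(I+tA_T)$.
It is positive for all real $t$, and
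$$
\int_{\mathcal B}\det(I+tA_T)\,dm(T)=m(\mathcal B)<\infty .
$$
Where this polynomial is not constant, it tends to $+\infty$ with $t$.
By Fatou's lemma, this happens only on a null set. That set is open,
so it is empty. Thus $\det(I+tA_T)\equiv1$. It follows that every
$A_T$ is nilpotent, that
$$
J_t^{-1}=I-tA_T+t^2A_T^2-\cdots
$$
is a polynomial in $t$, and that $\Psi_t$ preserves $m$. By the
Poincar\'e recurrence theorem, recurrent vectors are dense in
$\mathcal B$.

Now let $\Phi$ be parallel along $\Gamma$. Then
$\Phi(\varphi_t(y))=\Pi_t\Phi(y)$. We differentiate this in $y$ by
Lemma 1, and rewrite \eqref{eq:2}, to obtain
\begin{equation}\label{eq:5}
\big(\Pi_t^{-1}(\nabla\Phi)_{\gamma(t)}\big)(X)=\nabla_{J_t^{-1}X}\Phi,
\qquad
\big(\Pi_t^{-1}R_{\gamma(t)}\big)(X,Y)=R_x(J_t^{-1}X,J_t^{-1}Y).
\end{equation}
Both right-hand sides are polynomials in $t$. If $T$ is recurrent,
then $\gamma(t_k)\to x$ for some $t_k\to\infty$. So these polynomials
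are bounded on the sequence $t_k$, and hence they are constant. The
vanishing of their linear terms gives \eqref{eq:4} and \eqref{eq:3}.
By density and linearity, these equations hold for every $T\in\Gamma$.
Finally, \eqref{eq:4} shows that the first expression in \eqref{eq:5}
is independent of $t$ for every $T$. Thus $\nabla\Phi$ is parallel
along $\Gamma$. \qed

\begin{lemma}
Every vector $A_TX$ is Jacobi-null. If {\rm (C)} holds, then $\Gamma$
is parallel on $V$.
\end{lemma}

{\sf Proof.} Let $D_x\subset\Gamma_x^\perp$ be the span of all the
vectors $A_TX$ at $x$. By \eqref{eq:1}, the field $P$ is parallel along
$\Gamma$. Three applications of Lemma 4 give
\begin{equation}\label{eq:6}
\nabla_ZP=0,\qquad \nabla_Z(\nabla P)=0,\qquad \nabla_Z(\nabla^2P)=0
\qquad\text{for } Z\in D .
\end{equation}
The first of these equations says that $A_TZ=0$ for all $T\in\Gamma$.
Putting $Y=Z$ in \eqref{eq:3}, we get
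\begin{equation}\label{eq:7}
R(Z',Z)=0\qquad\text{for } Z,Z'\in D .
\end{equation}

Take a vector field $Z=A_TX$, where $T$ is a local section of $\Gamma$
and $X$ is a vector field. Let $Y$ be any vector field, and put
$W=\nabla_YZ$. We write
$\nabla^2_{Y,Z}=\nabla_Y\nabla_Z-\nabla_{\nabla_YZ}$. If $\Phi$ is $P$
or $\nabla P$, then \eqref{eq:6} gives
$$
\nabla^2_{Y,Z}\Phi=-\nabla_W\Phi,\qquad
\nabla^2_{Z,Y}\Phi=\big(\nabla_Z(\nabla\Phi)\big)(Y)=0 .
$$
By the Ricci identity,
\begin{equation}\label{eq:8}
R(Y,Z)\cdot\Phi=-\nabla_W\Phi,\qquad \Phi=P,\ \nabla P,
\end{equation}
where the curvature acts on tensors as a derivation.

Every curvature endomorphism is skew and annihilates $\Gamma$, so it
commutes with $P$. This has two consequences: $\nabla^2P$ is symmetric
in its two arguments, and \eqref{eq:8} with $\Phi=P$ gives
$\nabla_WP=0$ identically. Hence, for every vector field $X'$,
$$
\big(\nabla_W(\nabla P)\big)(X')=\nabla^2_{W,X'}P=\nabla^2_{X',W}P
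=-\nabla_{\nabla_{X'}W}P .
$$
On the other hand,
$$
\big(R(Y,Z)\cdot\nabla P\big)(X')
=[R(Y,Z),\nabla_{X'}P]-\nabla_{R(Y,Z)X'}P .
$$
So \eqref{eq:8} with $\Phi=\nabla P$ becomes
$$
[R(Y,Z),\nabla_{X'}P]=\nabla_{R(Y,Z)X'+\nabla_{X'}W}\,P .
$$
Applying both sides to a vector $T'\in\Gamma$, we find
$$
R(Y,Z)A_{T'}X'=A_{T'}\big(R(Y,Z)X'+\nabla_{X'}W\big)\in D .
$$
Thus $R(Y,Z)D\subset D$. But for $Z',Z''\in D$, equation \eqref{eq:7}
gives
$$
\langle R(Y,Z)Z',Z''\rangle=\langle R(Z',Z'')Y,Z\rangle=0 .
$$
Therefore $R(Y,Z)D=0$, and in particular $R(Y,Z)Z=0$.

Under (C), it follows that $A_TX\in\Gamma\cap\Gamma^\perp=0$. This
means that $\Gamma$ is parallel. \qed

\textbf{6. Sufficient conditions for (C).}
The following lemma is purely algebraic.

\begin{lemma}
Every Jacobi-null vector at $x$ lies in $\Gamma_x$ in each of the
following cases:
\begin{itemize}
\item[(a)] The sectional curvature at $x$ does not take both signs.
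In this case $\Gamma_x=\ker\Ric_x$.
\item[(b)] The Ricci tensor is definite on $\Gamma_x^\perp$. This
holds, for example, if $\mu(x)\ge n-2$.
\item[(c)] The metric is K\"ahler, and the holomorphic sectional
curvature at $x$ does not take both signs.
\end{itemize}
\end{lemma}

{\sf Proof.} Let $Z$ be Jacobi-null.

(a) For all $X$ and $Y$, the function
$$
\langle R(X+tZ,Y)Y,X+tZ\rangle
=\langle R(X,Y)Y,X\rangle+2t\langle R(Z,Y)Y,X\rangle
$$
does not change sign. Hence $R(Z,Y)Y=0$ for all $Y$. The trilinear
form $\langle R(Z,X)Y,Y'\rangle$ is then skew in all three arguments
$X,Y,Y'$. Its cyclic sum vanishes by the first Bianchi identity, so
the form is zero and $Z\in\Gamma_x$.

If $v\in\ker\Ric_x$, then the symmetric operator $R(\cdot,v)v$ is
semidefinite and has zero trace. So $v$ is Jacobi-null, and
$v\in\Gamma_x$. The inclusion $\Gamma_x\subset\ker\Ric_x$ is clear.

(b) The component $Z'$ of $Z$ in $\Gamma_x^\perp$ is also Jacobi-null.
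Hence $\Ric(Z',Z')=0$, and $Z'=0$.

(c) Let $\mathsf J$ be the complex structure, and put
$H(X)=\langle R(X,\mathsf JX)\mathsf JX,X\rangle$. By the K\"ahler
symmetries, $\mathsf JZ$ is Jacobi-null too. The coefficient of $t^2$
in $H(X+tZ)$ is a linear combination of
$\langle R(X,Z)Z,X\rangle$ and
$\langle R(X,\mathsf JZ)\mathsf JZ,X\rangle$, so it vanishes. The
coefficients of $t^3$ and $t^4$ vanish because
$R(Z,\mathsf JZ)\mathsf JZ=0$. Thus $H(X+tZ)$ is an affine function of
$t$ which does not change sign, and it is constant. The same holds
with $\mathsf JZ$ in place of $Z$.

It follows that $H=H\circ\pi$, where $\pi$ is the orthogonal
projection with kernel spanned by $Z$ and $\mathsf JZ$. A K\"ahler
curvature tensor is determined by $H$. Hence $R=\pi^*R$ as
four-linear forms, and $Z\in\Gamma_x$. \qed

\textbf{7. Proofs of Theorems 1 and 2.}
Let $M$ satisfy the hypotheses of Theorem 2. Suppose that the open set
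$$
O=\{x\in M: e(x)<\nu\}
$$
is not empty. Let $V\subset O$ be the set where $\mu|_O$ attains its
minimum. It is open and nonempty, and it has finite volume.

We claim that $V$ is saturated. Suppose that a geodesic $\gamma$ is
tangent to $\Gamma$ at $\gamma(0)\in V$ and first leaves $V$ at time
$b>0$. By Lemma 3, both $e$ and $\mu$ have the same values at
$\gamma(b)$ as at $\gamma(0)$. The equality for $e$ gives
$\gamma(b)\in O$, and then the equality for $\mu$ gives
$\gamma(b)\in V$. This contradiction proves the claim.

By Lemma 5, the bundle $\Gamma$ is parallel on $V$. It is also flat,
so it is locally spanned by parallel vector fields. Such fields are
annihilated by all $\nabla^jR$. Hence $e=\mu\ge\nu$ on $V$, contrary
to $V\subset O$. We conclude that $e\ge\nu$ on all of $M$.

Since $e$ is upper semicontinuous and takes finitely many values, it
is locally constant on an open dense set. Lemma 2 now gives (i).

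The open set $U=\{\mu=\nu\}$ is saturated by Lemma 3, so $\Gamma$ is
parallel on $U$ by Lemma 5. On the universal cover $\widetilde U$ of a
component of $U$, the bundle $\Gamma$ has a parallel orthonormal frame
$T_1,\ldots,T_\nu$. These are commuting Killing fields, and they are
complete because $U$ is saturated. Their dual one-forms are the
differentials of functions $f_1,\ldots,f_\nu$ with
$T_if_j=\delta_{ij}$. The flows of the $T_i$ therefore give an isometry
$$
\RR^\nu\times\{f_1=\cdots=f_\nu=0\}\longrightarrow\widetilde U .
$$
This proves (ii).

If the metric is real-analytic, the infinitesimal holonomy algebra at
any point is the Lie algebra of the holonomy group (\cite{KN},
Chapter II, \S10, and Chapter III, \S9). By the de Rham theorem, the
Euclidean factor of the universal cover of $M$ has dimension $e(x)$
for every $x$. For $x\in U$ we have $\nu\le e(x)\le\mu(x)=\nu$. This
proves (iii) and completes the proof of Theorem 2.

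Theorem 1 follows from Theorem 2 and Lemma 6(a), which gives (C) and
the equality $r=n-\nu$.

It remains to prove the corollary. By the theorem of Cheeger and
Gromoll \cite{CG}, the universal cover of $M$ is a product of $\RR^k$
and a compact simply connected manifold, and $\pi_1(M)$ contains
$\mathbb Z^k$ as a subgroup of finite index. Theorem 1(iii) gives
$k=n-r$. By analyticity, the Ricci tensor has rank $r$ on an open
dense set. \qed

\makeatletter \renewcommand{\@biblabel}[1]{\hfill#1.}\makeatother
\end{document}
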